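\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{example}{Example}[section]
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\dF}{\dim_{\mathcal F}}
\newcommand{\dH}{\dim_{\mathcal H}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Apollonian gaskets and continued fractions]{Fourier dimension of Apollonian gaskets and continued fraction Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

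\begin{abstract}
A Borel set $E\subset\R^d$ is called Salem if
\[
\dF E=\dH E .
\]
Many fractals generated by M\"obius maps are known to have positive Fourier dimension. We show that they need not be Salem. Every integral Apollonian gasket has Fourier dimension exactly $1$, although its Hausdorff dimension is $1.3056\ldots$. On the line, there are continued fraction Cantor sets with Hausdorff dimension arbitrarily close to $1$ and Fourier dimension at most $1/2$. We also give a lower bound for all such Cantor sets. The proofs study averages of a Fourier transform over families of dilations.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Fourier dimension of nonlinear fractals}
For a Borel set $E\subset\R^d$, let $\dF E$ be the supremum of the $s\le d$ for which some compactly supported probability measure $\mu$ on $E$ satisfies
\[
|\widehat\mu(\xi)|\lesssim|\xi|^{-s/2}.
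\]
One always has $\dF E\le\dH E$. Equality means that square root cancellation occurs at every frequency.

The middle third Cantor set has Fourier dimension zero, because its linear structure resonates with the frequencies $3^n$. Kaufman \cite{K} discovered that sets defined by continued fractions behave differently, and his result was extended by Queff\'elec and Ramar\'e \cite{QR} and by Jordan and Sahlsten \cite{JS}. Bourgain and Dyatlov \cite{BD} proved that limit sets of convex cocompact Fuchsian groups have positive Fourier dimension. Li, Naud and Pan \cite{LNP} did the same for Zariski dense Kleinian Schottky groups. For general nonlinear iterated function systems, see \cite{SS,AHW1,BS}. Recently Algom, Rodriguez Hertz and Wang \cite{AHW2} obtained absolute continuity of convolutions of nonlinear self-conformal measures in the range that the Salem property would predict.

The decay exponents in these works fall well short of the Hausdorff dimension. This leaves a basic question: does nonlinearity force the Salem property? To our knowledge, it has not been decided for any continued fraction Cantor set, or for any Zariski dense limit set of fractional dimension. We answer it negatively in both settings.

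Our lower bound for Cantor sets draws on the proof of a theorem of Iosevich, Mattila, Palsson, Pham, Pham, Senger and Shen.

\begin{known}[{\cite[Theorem 1.1]{IMP}}]
For Borel sets $E\subset\R^d$ and $T\subset\R_{>0}$, the set $TE=\{rx:r\in T,\ x\in E\}$ satisfies $\dF(TE)\ge\dH E+\dH T-d$.
\end{known}

The idea of their proof is that the image of $\mu\times\zeta$ under $(x,r)\mapsto rx$ has Fourier transform
\begin{equation}\label{avg}
\int\widehat\mu(r\xi)\,d\zeta(r),
\end{equation}
and that this average is small when $\zeta$ is spread out. In our lower bound, the dilations come from the denominators of continued fractions, and we show that the average is small. For upper bounds, we integrate theta series against $\mu$. The result resembles \eqref{avg}, with $\zeta$ on the perfect squares of $\Z$ or $\Z[i]$, and we show that the average is large for \emph{every} measure $\mu$ on the fractal.

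\subsection{Apollonian gaskets}
Take four mutually tangent, disjoint open discs in the Riemann sphere, and repeatedly inscribe a disc in each remaining curvilinear triangle. The set of points of $\C$ lying in none of the discs is an \emph{Apollonian gasket}. It is \emph{integral} if all the discs have integer curvature. A gasket is the limit set of a Zariski dense, geometrically finite group, and its Hausdorff dimension is $1.3056\ldots$; see \cite{Bo,GLMWY,Mc}.

\begin{theorem}\label{apollo}
Let $G$ be an integral Apollonian gasket.
\begin{itemize}
\item[(i)] There is $c>0$ such that every Borel probability measure $\mu$ carried by $G$ satisfies
\[
\limsup_{|\xi|\to\infty}|\xi|^{1/2}|\widehat\mu(\xi)|\ge c .
\]
\item[(ii)] $\dF G=1$. In particular, $G$ is not Salem.
\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[]
\item[(i)] No invariance or regularity of $\mu$ is assumed. The theorem applies to the Patterson--Sullivan measure and to every Gibbs measure on $G$.
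\item[(ii)] The rate in (i) is attained by arc length on any circle of $G$. Thus no measure on the gasket has a faster rate of decay than a single circle.
\end{itemize}
\end{remark}

\subsection{Continued fraction Cantor sets}
Let $\mathcal B$ be a finite set of at least two words in the positive integers, none a prefix of another. The \emph{Gauss--Cantor set} $K(\mathcal B)$ consists of the numbers $[0;a_1,a_2,\dots]$ whose sequence of partial quotients is a concatenation of words from $\mathcal B$. All these sets are nonlinear, in the sense of not being essentially affine \cite[Proposition 1]{Mo}. For alphabets, that is, for words of length one, the best explicit bound that we know of is the following.

\begin{known}[\cite{QR}]\label{thmQR}
If $A$ is a finite alphabet and $\delta=\dH K(A)>1/2$, then
\[
\dF K(A)\ge\frac{2\delta(2\delta-1)}{(2\delta+1)(4-\delta)}.
\]
\end{known}

The smallest counterexamples that we give use even digits.

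\begin{theorem}\label{even}
\begin{itemize}
\item[]
\item[(i)] There is $c>0$ such that every Borel probability measure $\mu$ carried by the irrationals in $(0,1)$ with only even partial quotients satisfies
\[
\limsup_{|\xi|\to\infty}|\xi|^{1/4}|\widehat\mu(\xi)|\ge c .
\]
\item[(ii)] If $A$ is a finite set of even positive integers containing $2,4,6,8,10,12$, then
\[
0<\dF K(A)\le\tfrac12<\dH K(A).
\]
\end{itemize}
\end{theorem}

The failure persists up to full dimension.

\begin{theorem}\label{general}
\begin{itemize}
\item[]
\item[(i)] For every $s<1$ there is a Gauss--Cantor set $K$ with $\dH K\ge s$ and $\dF K\le1/2$.
\item[(ii)] Every Gauss--Cantor set $K$ satisfies $\dF K\ge\dH K-2/3$.
\end{itemize}
\end{theorem}

The set $\Bad$ of badly approximable numbers contains every $K(\{1,\dots,M\})$, and the dimensions of these sets tend to $1$ by Jarn\'ik's theorem \cite{J}. Theorem \ref{thmQR} therefore gives $\dF\Bad\ge2/9$, and part (ii) improves this.

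\begin{corollary}
$\dF\Bad\ge1/3$.
\end{corollary}

\begin{remark}
\begin{itemize}
\item[]
\item[(i)] Whether $\Bad$ is Salem is an open problem, recorded for instance in \cite{TZ}. We do not settle it. Theorem \ref{general}(i) shows that no lower bound for Gauss--Cantor sets in terms of Hausdorff dimension alone can exceed $1/2$. We also leave open the Fourier dimension of gaskets that are not similar to integral ones.
\item[(ii)] The theta transformation laws used below are classical. On hyperbolic space they appear in work of Kubota \cite{Ku}. The renormalization of theta sums along continued fractions goes back to Hardy and Littlewood \cite{HL}; see also \cite{BG}. Our choice of sets is related to the reciprocity obstructions for thin groups and semigroups found in \cite{HKRS,RS}, although we use no result from those papers.
\item[(iii)] Hambrook and Yu \cite{HY} bounded Fourier dimensions from above by testing against sparse trigonometric sums. What is new here is that suitable theta series are bounded below at every point of the fractal. The proof of Theorem \ref{general}(ii) follows Kaufman's scheme, with the sum completed over both denominators.
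\end{itemize}
\end{remark}

Section \ref{s2} collects background and the lemmas on theta series. Theorem \ref{apollo} is proved in Section \ref{s3}, and Theorems \ref{even} and \ref{general} in Section \ref{s4}. Section \ref{s5} contains examples.

\section{Preliminaries}\label{s2}
The notation $X\lesssim Y$ means $X\le CY$, where $C$ may depend on the set under study. We identify $\R^2$ with $\C$, so that $\xi\cdot z=\re(\bar\xi z)$, and we put $\widehat\mu(\xi)=\int e^{-2\pi i\xi\cdot z}d\mu(z)$. Square roots are principal. The upper half-plane is $\HH^2$, and $\HH^3=\{(z,t):z=x+iy\in\C,\ t>0\}$ carries the hyperbolic metric.

\subsection{Continued fractions, pressure, and conformal measures}
For a word $w=a_1\dots a_k$, let $p_j/q_j=[0;a_1,\dots,a_j]$, with $q_0=1$ and $p_0=0$. Write $q(w)=q_k$, $q'(w)=q_{k-1}$ and
\[
f_w(y)=\frac{p_k+p_{k-1}y}{q_k+q_{k-1}y}.
\]
Since $p_kq_{k-1}-p_{k-1}q_k=(-1)^{k-1}$, we have
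\begin{equation}\label{cf}
q_{k-1}f_w(y)-p_{k-1}=\frac{(-1)^{k-1}}{q_k+q_{k-1}y},\qquad
f_w(y)=\frac{p_k}{q_k}+\frac{(-1)^ky}{q_k(q_k+q_{k-1}y)}.
\end{equation}
We also recall that $q(v)q(w)\le q(vw)\le2q(v)q(w)$. As $q_{k-1}/q_k=[0;a_k,\dots,a_1]$, at most two words share a given pair $(q,q')$.

We use the following standard facts \cite{MU}. The pressure
\[
P_{\mathcal B}(s)=\lim_{n\to\infty}\frac1n\log\sum_{w\in\mathcal B^n}q(w)^{-2s}
\]
is strictly decreasing, and its zero is $\delta=\dH K(\mathcal B)\in(0,1)$. There is a probability measure $\mu$ on $K(\mathcal B)$, the conformal measure, such that $\mu(B(x,r))\lesssim r^\delta$ and, for continuous $\varphi$,
\begin{equation}\label{conf}
\int\varphi\,d\mu=\sum_{w\in\mathcal B}\int\varphi(f_w(y))\,|f_w'(y)|^\delta\,d\mu(y).
\end{equation}

\subsection{Some lemmas}
Let $\mathcal O=\Z$ if $d=1$, and $\mathcal O=\Z[i]$ if $d=2$. For a bounded function $\phi$ on a lattice $m^{-1}\mathcal O$, define
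\[
\Theta_\phi(z,t)=t^{d/4}\sum_n\phi(n)\,e^{-\pi t|n|^2+i\pi\re(n^2z)},\qquad z\in\R^d,\ t>0 .
\]
Integrating $\Theta_\phi$ against $\mu$ gives an average of the form \eqref{avg} over the similarities $z\mapsto n^2z$.

\begin{lemma}\label{squares}
Every Borel probability measure $\mu$ on $\R^d$ satisfies
\[
\limsup_{t\to0}\Big|\int\Theta_\phi(z,t)\,d\mu(z)\Big|\le C_\phi\limsup_{|\xi|\to\infty}|\xi|^{d/4}|\widehat\mu(\xi)| .
\]
\end{lemma}

\begin{proof}
The integral equals
\[
t^{d/4}\sum_n\phi(n)e^{-\pi t|n|^2}\,\widehat\mu(-\bar n^2/2).
\]
Let $\ell$ be larger than the upper limit on the right. Then $|\widehat\mu(-\bar n^2/2)|\le2^{d/4}\ell|n|^{-d/2}$ for all but finitely many $n$. The exceptional terms contribute $O(t^{d/4})$. The lemma follows from $\sum_{n\neq0}e^{-\pi t|n|^2}|n|^{-d/2}\lesssim_m t^{-d/4}$.
\end{proof}

Now let $d=2$. For $p=(z,t)\in\HH^3$, put
\[
g_p(n)=t^{1/2}e^{-\pi t|n|^2+i\pi\re(n^2z)},\qquad S(z,t)=\frac{(z,t)}{|z|^2+t^2}.
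\]
Let $\mathcal T$ be the vector space of all $\Theta_\phi$ with $\phi$ defined on $m^{-1}\Z[i]$ and $m\Z[i]$-periodic, for some positive integer $m$.

\begin{lemma}\label{poisson}
For every positive integer $m$ and every $\beta\in\C$,
\begin{equation}\label{PS}
\sum_{n\in m^{-1}\Z[i]}e^{2\pi i\,n\cdot\beta}g_p(n)=m^2\sum_{n\in m\Z[i]-\beta}g_{Sp}(in).
\end{equation}
The space $\mathcal T$ is invariant under composition with $S$ and with the translations $z\mapsto z+\theta$, $\theta\in\Q(i)$.
\end{lemma}

\begin{proof}
View $n$ as a real column vector. Then $g_p(n)=t^{1/2}\exp(-\pi n^T(tI-iX)n)$, where
\[
X=\begin{pmatrix}x&-y\\-y&-x\end{pmatrix},\qquad X^2=|z|^2I .
\]
Let $\Delta=|z|^2+t^2$. The matrix $tI-iX$ has eigenvalues $t\pm i|z|$ and inverse $(tI+iX)/\Delta$. Diagonalizing $X$ by a rotation, we find
\[
\widehat{g_p}(n)=(t/\Delta)^{1/2}\exp\big(-\pi n^T(tI+iX)n/\Delta\big)=g_{Sp}(in).
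\]Poisson summation gives \eqref{PS}. An admissible $\phi$ is a finite combination of characters $e^{2\pi in\cdot\beta}$ with $\beta\in m^{-1}\Z[i]$. Since $S$ is an involution, \eqref{PS} shows that $\Theta_\phi\circ S\in\mathcal T$. Translation by $\theta$ multiplies $\phi(n)$ by $e^{i\pi\re(n^2\theta)}$, which is periodic on $m^{-1}\Z[i]$ when $\theta\in\Q(i)$.
\end{proof}

We turn to $d=1$. For $\sigma\in\HH^2$, consider Jacobi's functions
\[
\vartheta_3(\sigma)=\sum_{n\in\Z}e^{i\pi n^2\sigma},\qquad
\vartheta_4(\sigma)=\vartheta_3(\sigma+1),\qquad
\vartheta_2(\sigma)=\sum_{n\in\Z+1/2}e^{i\pi n^2\sigma},
\]
and set $h=(h_1,h_2,h_3)^T=e^{-i\pi/8}(\vartheta_3,\vartheta_4,\vartheta_2)^T$. The classical identities \cite[Chapter I]{Mu} read
\begin{equation}\label{jacobi}
h(\sigma+1)=Dh(\sigma),\quad h(-1/\sigma)=(\sigma/i)^{1/2}Lh(\sigma),\quad h(-\bar\sigma)=e^{-i\pi/4}\overline{h(\sigma)},
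\end{equation}
where $D(v_1,v_2,v_3)=(v_2,v_1,e^{i\pi/4}v_3)$ and $L(v_1,v_2,v_3)=(v_1,v_3,v_2)$. Summing the series directly gives
\begin{equation}\label{size}
|\vartheta_3(\sigma)-1|<0.42,\qquad\max_j|h_j(\sigma)|<2\qquad\text{for }\im\sigma\ge\tfrac12 .
\end{equation}

Define real-linear maps of $\C^3$ by $\rho(a)v=\overline{LD^av}$ and $\rho(a_1\dots a_k)=\rho(a_1)\cdots\rho(a_k)$. These maps permute the coordinates, multiply them by eighth roots of unity, and possibly conjugate them. Hence they lie in a finite group. Call a word $w$ \emph{tame} if
\[
\re(\rho(w)v)_1=\re v_1\qquad\text{for all }v\in\C^3 .
\]
Even letters are tame, and so are words with $\rho(w)=\mathrm{id}$. A concatenation of tame words is tame.

Put $F_a(\sigma)=1/(a+\bar\sigma)$ and $F_w=F_{a_1}\circ\dots\circ F_{a_k}$. This is a bijection of $\HH^2$. It equals $f_w(\sigma)$ for even $k$ and $f_w(\bar\sigma)$ for odd $k$.

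\begin{lemma}\label{transform}
For every word $w=a_1\dots a_k$ and $\sigma\in\HH^2$,
\[
h(F_w\sigma)=\rho(w)\big[(q_k+q_{k-1}\sigma)^{1/2}h(\sigma)\big].
\]
\end{lemma}

\begin{proof}
We have $F_a\sigma=-1/u$ with $u=-\overline{(a+\sigma)}$, and $(u/i)^{1/2}=e^{i\pi/4}\,\overline{(a+\sigma)^{1/2}}$. So \eqref{jacobi} gives the case $k=1$. Suppose the formula holds for $w$, and append a letter $a$. Since $\rho(a)$ is antilinear,
\[
h(F_wF_a\sigma)=\rho(w)\rho(a)\Big[\Big(q_k+\frac{q_{k-1}}{a+\sigma}\Big)^{1/2}(a+\sigma)^{1/2}h(\sigma)\Big].
\]
The two radicands lie in opposite half-planes. Their square roots therefore multiply to $(q_{k+1}+q_k\sigma)^{1/2}$.
\end{proof}

For real $x$ and $t>0$, put
\[
\Phi(x,t)=t^{1/4}\re h_1(x+it).
\]
This is the real part of $\Theta_\phi(x,t)$ with $\phi\equiv e^{-i\pi/8}$ on $\Z$. For an irrational $x=[0;a_1,a_2,\dots]$, the intervals $I_k=(q_k^{-2},q_{k-1}^{-2}]$, $k\ge1$, partition $(0,1]$.

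\begin{lemma}\label{positive}
Let $t\in I_k$. Put $\eta=|q_{k-1}x-p_{k-1}|$ and $H=(\eta^2/t+q_{k-1}^2t)^{-1}$. Then:
\begin{itemize}
\item[(i)] $1/2<H\le2a_k$ and $|\Phi(x,t)|\le2H^{1/4}$.
\item[(ii)] If $a_1\dots a_k$ is tame, then $\Phi(x,t)\ge\frac12H^{1/4}$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w=a_1\dots a_k$, and write $x=f_w(x_k)$ with $0<x_k<1$. By \eqref{cf},
\[
\eta=\frac1{q_k+q_{k-1}x_k}<\frac1{q_k}.
\]
As $t\in I_k$, this gives $1/H<2$. Also $H\le(2\eta q_{k-1})^{-1}\le(a_k+2)/2\le2a_k$.

Write $x+it=F_w\sigma$, and put $J=q_k+q_{k-1}\sigma$. Apply the first identity in \eqref{cf} at $\sigma$ or $\bar\sigma$, and compare with its value at $x_k$. Since $\im J>0$, we obtain
\[
1/J=\eta-iq_{k-1}t .
\]
Thus $0<\arg J<\pi/2$ and $\im\sigma=t|J|^2=H$. Lemma \ref{transform} now gives
\[
\Phi(x,t)=H^{1/4}\re\big(\rho(w)[e^{i(\arg J)/2}h(\sigma)]\big)_1 ,
\]
and (i) follows from \eqref{size}.

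If $w$ is tame, the right side equals $H^{1/4}\re(e^{i\alpha}\vartheta_3(\sigma))$, where $\alpha=\frac12\arg J-\frac\pi8$. Here $|\alpha|<\pi/8$. By \eqref{size}, the real part is at least $\cos(\pi/8)-0.42>1/2$.
\end{proof}

\section{Proof of Theorem \ref{apollo}}\label{s3}
Arc length on a circle has Fourier transform $O(|\xi|^{-1/2})$, so $\dF G\ge1$. Hence (ii) follows from (i). To prove (i), we construct a function in $\mathcal T$ that is bounded below above the gasket.

\subsection{An invariant theta series}
Let $G_0$ be the strip gasket generated by the discs
\[
B_1=\{y<0\},\quad B_2=\{y>1\},\quad B_3=\{|z-\tfrac i2|<\tfrac12\},\quad B_4=\{|z-1-\tfrac i2|<\tfrac12\}.
\]
Each disc of its packing bounds an open hyperbolic half-space, and these half-spaces are disjoint. Let $\mathcal C\subset\HH^3$ be the complement of their union.

Let $W$ be the group generated by $S$ and the reflections
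\[
R_0:x\mapsto-x,\qquad R_1:x\mapsto1-x,\qquad R_2:y\mapsto1-y .
\]
The maps $R_2$, $S$, $R_1$ permute the four discs by the transpositions $(B_1B_2)$, $(B_2B_3)$, $(B_3B_4)$, respectively. The map $R_0$ fixes $B_1,B_2,B_3$ and sends $B_4$ to the other disc tangent to these three. A packing is determined by any four mutually tangent discs in it. Therefore $W$ preserves the packing, and hence $\mathcal C$.

Write $n=a+ib$, so that $\re(n^2z)=(a^2-b^2)x-2aby$, and put $\beta=(1+i)/2$. Define
\[
U_0(p)=\sum_{n\in\Z[i]}g_p(n),\qquad U_1(p)=\sum_{n\in\Z[i]}(-1)^{a+b}g_p(n),\qquad U_2(p)=\sum_{n\in\Z[i]+\beta}g_p(n),
\]
and
\[
U_3=U_2\circ R_2,\qquad V=U_0+U_1+U_2+U_3 .
\]
These functions are real, since $g_p(in)=\overline{g_p(n)}$. The substitution $b\mapsto-b$ shows that $U_3(z,t)=U_2(z-i,t)$. So $V\in\mathcal T$ by Lemma \ref{poisson}.

\begin{lemma}\label{invariant}
$V$ is invariant under $W$.
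\end{lemma}

\begin{proof}
We check that each generator permutes the $U_j$.

Exchanging $a$ and $b$ shows that $R_0$ fixes every $U_j$.

The translation $x\mapsto x+1$ multiplies $g_p(n)$ by $e^{i\pi(a^2-b^2)}$. This factor is $(-1)^{a+b}$ on $\Z[i]$ and $1$ on $\Z[i]+\beta$. So $R_1$ exchanges $U_0$ and $U_1$, and fixes $U_2$ and $U_3$.

On $\Z[i]$ we have $e^{-2\pi iab}=1$. The substitution $b\mapsto-b$ then shows that $R_2$ fixes $U_0$ and $U_1$. By definition it exchanges $U_2$ and $U_3$.

By \eqref{PS} with $m=1$, the inversion $S$ fixes $U_0$ and exchanges $U_1$ and $U_2$. The mirrors of $S$ and $R_2$ meet at angle $\pi/3$, so $SR_2S=R_2SR_2$. Consequently
\[
U_3\circ S=U_1\circ SR_2S=U_1\circ R_2SR_2=U_1\circ SR_2=U_3 .\qedhere
\]
\end{proof}

\begin{lemma}\label{core}
$V\ge1/10$ at every point within hyperbolic distance $1/10$ of $\mathcal C$.
\end{lemma}

\begin{proof}
We first estimate $V$ for $t\ge1/2$. The sum $U_0+U_1$ is twice the sum of $g_p$ over $(1+i)\Z[i]$, and its term $n=0$ contributes $2t^{1/2}$. The four terms with $|n|^2=1/2$ contribute $4t^{1/2}e^{-\pi t/2}\cos(\pi y/2)$ to $U_2$, and $4t^{1/2}e^{-\pi t/2}\sin(\pi y/2)$ to $U_3$. All other terms of $t^{-1/2}V$ have total absolute value at most
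\[
2\sum_{n\in\Z[i]\setminus\{0\}}e^{-\pi|n|^2}+2\sum_{\substack{n\in\Z[i]+\beta\\|n|^2>1/2}}e^{-\pi|n|^2/2}<2(0.181+0.162)<0.7 .
\]
Hence
\[
t^{-1/2}V(z,t)\ge1.3+4\sqrt2\,e^{-\pi t/2}\sin\Big(\frac{\pi y}2+\frac\pi4\Big),\qquad t\ge\tfrac12 .
\]
The sine is nonnegative for $-1/2\le y\le3/2$, and $4\sqrt2\,e^{-\pi/2}<1.18$. Thus $V\ge1/10$ on
\[
\Omega=\{t\ge1\}\cup\{t\ge\tfrac12,\ -\tfrac12\le y\le\tfrac32\}.
\]

Now take $p\in\mathcal C$. Using $R_0,R_1,R_2$, move it to a point with $0\le x\le1/2$ and $y\le1/2$. This point lies in $\mathcal C$, so $y\ge0$. If its height $t$ is less than $3/5$, then $|z|^2+t^2<0.86$, and $S$ multiplies the height by more than $1.16$. Repeating these two moves finitely many times, we reach a point of $Wp$ with $0\le y\le1/2$ and $t\ge3/5$.

The hyperbolic ball of radius $1/10$ about this point has heights between $te^{-1/10}$ and $te^{1/10}$, and horizontal radius $t\sinh(1/10)$. Its heights exceed $1/2$. If one of them is below $1$, then the horizontal radius is less than $0.12$. In either case the ball lies in $\Omega$. Lemma \ref{invariant} completes the proof.
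\end{proof}

\subsection{Passing to an integral gasket}
Every gasket is a M\"obius image of $G_0$, and statement (i) is invariant under similarities. We may therefore assume that $G=\Psi(G_0)$, where either $\Psi$ is the identity or
\[
\Psi(z,t)=S(z-\theta,t),\qquad\theta=u+iv\in\C .
\]
After this normalization the curvatures of $G$ are integer multiples of some $\lambda>0$.

In the second case, the signed curvatures of $\Psi(B_1),\dots,\Psi(B_4)$ are
\begin{equation}\label{curv}
2v,\qquad2(1-v),\qquad2(u^2+v^2-v),\qquad2((u-1)^2+v^2-v).
\end{equation}
The first two add up to $2$, so $\lambda$ is rational, and hence so is $v$. The last two differ by $2(1-2u)$, so $u$ is rational. Thus $\theta\in\Q(i)$. In both cases Lemma \ref{poisson} gives
\[
V\circ\Psi^{-1}=\Theta_\phi\in\mathcal T
\]
for some $\phi$. Since $\Psi$ is an isometry of $\HH^3$, Lemma \ref{core} shows that $\Theta_\phi\ge1/10$ within distance $1/10$ of $\Psi(\mathcal C)$.

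Let $z\in G$. The point $(z,t)$ lies in no half-space over a bounded disc or a half-plane of the packing. So it belongs to $\Psi(\mathcal C)$, unless the packing contains the exterior of a circle $\{|z-z_0|=r\}$ and $(z,t)$ lies outside the hemisphere over this circle. In that event, its distance $\tau$ from the hemisphere satisfies
\[
\sinh\tau=\frac{|z-z_0|^2+t^2-r^2}{2rt}\le\frac t{2r}.
\]
The hemisphere is contained in $\Psi(\mathcal C)$, because the half-spaces are disjoint. We conclude that there is $t_0>0$ with
\[
\Theta_\phi(z,t)\ge\tfrac1{10}\qquad\text{for all }z\in G,\ 0<t\le t_0 .
\]
Integrating against $\mu$ and applying Lemma \ref{squares} with $d=2$ proves (i). \qed

\section{Proofs of Theorems \ref{even} and \ref{general}}\label{s4}

\subsection{Proof of Theorem \ref{even}}
If all partial quotients of $x$ are even, then every initial word of $x$ is tame. Lemma \ref{positive} gives
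\[
\Phi(x,t)\ge2^{-5/4}\qquad\text{for all }0<t\le1 .
\]
Part (i) follows from Lemma \ref{squares} with $d=1$. In particular $\dF K(A)\le1/2$ in part (ii).

For a word in even letters we have $q_k/q_{k-1}\le a_k+1/2$. Hence
\[
P_A(1/2)\ge\log\sum_{a\in A}\frac1{a+1/2}\ge\log\Big(\frac25+\frac29+\frac2{13}+\frac2{17}+\frac2{21}+\frac2{25}\Big)>0 .
\]
So $\dH K(A)>1/2$, and Theorem \ref{thmQR} gives $\dF K(A)>0$. \qed

\subsection{Proof of Theorem \ref{general}(i)}
We allow arbitrary digits for a long stretch, correct the word to a tame one, and then insert one large even digit.

Let $0<s<1$. By Jarn\'ik's theorem, there is $M\ge2$ such that the alphabet $A=\{1,\dots,M\}$ has $P_A(s)>0$. The maps $\rho(u)$, with $u$ a word over $A$, form a subsemigroup of a finite group, and hence a subgroup. So there is $C_0$ with the following property. For each word $u$ over $A$, there is a word $u^*$ over $A$, of length at most $C_0$, with $\rho(uu^*)=\mathrm{id}$.

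For a large integer $n$, let $b=2n^5$ and
\[
\mathcal B=\{uu^*b:u\in A^n\},\qquad K=K(\mathcal B).
\]
The words of $\mathcal B$ are tame. They are distinguished by their first $n$ letters, so none is a prefix of another.

We first bound the Hausdorff dimension. Since $q(uu^*b)\lesssim_Mb\,q(u)$,
\[
e^{P_{\mathcal B}(s)}\ge\sum_{w\in\mathcal B}(2q(w))^{-2s}\gtrsim_Mn^{-10}\sum_{u\in A^n}q(u)^{-2s}.
\]
The last sum grows exponentially in $n$. Hence $\dH K\ge s$ for large $n$.

Now fix $x\in K$. If $a_k\le M$, then $q_k\le(M+1)q_{k-1}$, and Lemma \ref{positive}(i) gives
\[
\int_{I_k}|\Phi(x,t)|\,\frac{dt}t\le C_1:=4(2M)^{1/4}\log(M+1).
\]
If $k$ is the last position of a block, then $a_k=b$ and $a_1\dots a_k$ is tame. So $\Phi>0$ on $I_k$. The interval $[1/(q_kq_{k-1}),2/(q_kq_{k-1})]$ is contained in $I_k$, and on it
\[
1/H\le3q_{k-1}/q_k\le3/b .
\]
Lemma \ref{positive}(ii) yields
\[
\int_{I_k}\Phi(x,t)\,\frac{dt}t\ge\frac{\log2}2\Big(\frac b3\Big)^{1/4}.
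\]
The right side has order $n^{5/4}$. Fix $n$ so large that it exceeds $C_1(n+C_0)+1$.

Each complete block of $x$ now contributes at least $1$ to $\int\Phi(x,t)\,dt/t$. It occupies a bounded range of $\log t$, and an incomplete block contributes at least $-C_1(n+C_0)$. Therefore there are $c,C>0$ such that
\[
\int_T^1\Phi(x,t)\,\frac{dt}t\ge c\log\frac1T-C\qquad\text{for all }x\in K,\ 0<T<1 .
\]
Integrating against any probability measure $\mu$ on $K$, we get
\[
\limsup_{t\to0}\int\Phi(x,t)\,d\mu(x)\ge c .
\]
By Lemma \ref{squares}, $|\xi|^{1/4}|\widehat\mu(\xi)|$ does not tend to zero. Thus $\dF K\le1/2$. \qed

\subsection{Proof of Theorem \ref{general}(ii)}
Let $K=K(\mathcal B)$, let $\delta=\dH K$, and let $\mu$ be the conformal measure. Fix $|\xi|\ge2$ and put $Q=(4|\xi|)^{1/3}$.

Let $\mathcal W$ be the set of concatenations of words of $\mathcal B$, stopped as soon as $q(w)\ge Q$. Then $Q\le q(w)\le CQ$ on $\mathcal W$. By iteration, \eqref{conf} holds with $\mathcal W$ in place of $\mathcal B$. Taking $\varphi=1$ there shows that $\#\mathcal W\lesssim Q^{2\delta}$.

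For integers $q\ge1$ and $q'\ge0$, define
\[
J(q,q')=\int\exp\Big(2\pi i\,\frac\xi{q^2}\,\frac y{1+(q'/q)y}\Big)(q+q'y)^{-2\delta}\,d\mu(y).
\]
By \eqref{cf} and \eqref{conf},
\[
|\widehat\mu(\xi)|\le\sum_{w\in\mathcal W}|J(q(w),q'(w))| .
\]
This is an average of the type \eqref{avg}, with dilation factors $q^{-2}$. As in \cite{IMP}, we apply Cauchy--Schwarz. Each pair $(q,q')$ occurs at most twice, so by positivity we may complete the sum:
\begin{equation}\label{CS}
|\widehat\mu(\xi)|^2\lesssim Q^{2\delta}\sum_{0\le q'\le CQ}\ \sum_{Q\le q\le CQ}|J(q,q')|^2 .
\end{equation}

Fix $q'$. Expanding the square gives
\[
|J(q,q')|^2=\iint e^{2\pi i\psi(q)}\,\omega(q)\,d\mu(y_1)\,d\mu(y_2),
\]
where
\[
\psi(q)=\frac{\xi(y_1-y_2)}{(q+q'y_1)(q+q'y_2)},\qquad\omega(q)=\big((q+q'y_1)(q+q'y_2)\big)^{-2\delta}.
\]
On $[Q,CQ]$, the weight $\omega$ is decreasing and at most $Q^{-4\delta}$. The derivative $\psi'$ is monotone, and
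\[
|y_1-y_2|\lesssim|\psi'(q)|\le2|\xi|Q^{-3}=\tfrac12 .
\]
The Kusmin--Landau inequality \cite[Theorem 2.1]{GK} states that if $\psi'$ is monotone on an interval and stays at distance at least $\lambda$ from $\Z$, then the sum of $e^{2\pi i\psi(q)}$ over the integers in that interval is $O(1/\lambda)$. Together with partial summation and the bound $\mu(B(x,r))\lesssim r^\delta$, where $\delta<1$, it gives
\[
\sum_{Q\le q\le CQ}|J(q,q')|^2\lesssim Q^{-4\delta}\iint\min\Big\{Q,\frac1{|y_1-y_2|}\Big\}\,d\mu(y_1)\,d\mu(y_2)\lesssim Q^{1-5\delta}.
\]
Inserting this in \eqref{CS}, we obtain
\[
|\widehat\mu(\xi)|^2\lesssim Q^{2-3\delta}\lesssim|\xi|^{-(\delta-2/3)} .
\]
Hence $\dF K\ge\delta-2/3$. \qed

\section{Examples}\label{s5}

\begin{example}
Take $\theta=-i$ in \eqref{curv}. The four curvatures are $-2,4,4,6$, so $\Psi(G_0)$ is similar to the familiar bounded gasket with curvatures $(-1,2,2,3)$. This gasket has Fourier dimension $1$. Arc length on its outer circle has the best possible rate of decay among all probability measures on it.
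\end{example}

The next example shows that the obstruction is confined to a thin set of frequencies.

\begin{example}
Let $K=K(\{2,4,\dots,12\})$, let $\delta=\dH K>1/2$, and let $\mu$ be the conformal measure. The ball average estimate for Frostman measures \cite[Section 3.8]{Ma} gives
\[
\int_{|\xi|\le R}|\widehat\mu(\xi)|^2\,d\xi\lesssim R^{1-\delta}.
\]
So for each $c>0$, the frequencies $|\xi|\le R$ with $|\widehat\mu(\xi)|\ge cR^{-1/4}$ have measure $O(R^{3/2-\delta})=o(R)$. Nevertheless, the proof of Theorem \ref{even} shows that $|\widehat\mu(n^2/2)|\gtrsim n^{-1/2}$ for infinitely many integers $n\ge1$.
\end{example}

\begin{example}
For an alphabet with $\dH K(A)=0.9$, Theorem \ref{thmQR} gives a lower bound of about $0.166$ for the Fourier dimension, and Theorem \ref{general}(ii) gives about $0.233$. The latter bound is the larger one whenever $\dH K(A)\ge4/5$. Theorem \ref{general} as a whole says that
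\[
\frac13\le\lim_{s\to1}\ \inf\{\dF K:\ K\text{ a Gauss--Cantor set},\ \dH K\ge s\}\le\frac12 .
\]
The Salem property would have made this limit equal to $1$.
\end{example}

\end{document}
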